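\documentclass{amsart}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{geometry}
\usepackage[colorlinks,citecolor=black,linkcolor=black,urlcolor=black]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\St}{St}

\newcommand{\A}{\mathbb{A}}
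\newcommand{\F}{\mathbb{F}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\qlbar}{\overline{\mathbb{Q}}_\ell}
\newcommand{\rhobar}{\overline{\rho}}

\title[Torsion in the cohomology of $S$-arithmetic groups]{Frobenius weights and torsion in the cohomology of $S$-arithmetic groups over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the non-Eisenstein part of the integral $\ell$-adic cohomology of an $S$-congruence subgroup of $\SL_n$ over a global function field is torsion free and concentrated in the top degree $(n-1)|S|$. This holds for every $n$, every $S$ and every neat level, and for every prime $\ell$ outside an explicit finite set that does not depend on the level. The proof uses the global Galois action on the cohomology of a Drinfeld modular variety to identify its two extreme Frobenius weights at the pole, which turns a left resolution by automorphic forms into a right resolution. Under a genericity hypothesis we obtain the same result for norm one groups of division algebras. As an application of the geometry used in that case, we bound from below the degree in which a mod $\ell$ Hecke eigensystem can appear in the cohomology of a Ramanujan complex.
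\end{abstract}

\maketitle

\section{Introduction}

An $S$-arithmetic subgroup $\Gamma$ of a simply connected almost simple group over a global function field acts properly on a product of Bruhat--Tits buildings, one for each place in $S$. Its rational cohomology is known by the work of Garland \cite{garland}, Casselman \cite{casselman} and Harder \cite{harder}: it vanishes strictly between degree $0$ and the dimension of the building, and in the top degree it consists of automorphic forms that are Steinberg at $S$. These proofs rest on positivity, either of a Laplacian or of a unitary representation, and they give no information on torsion. With coefficients in $\F_\ell$ the lower cohomology does not vanish in general. By analogy with the vanishing conjectures of Calegari--Geraghty \cite{calegarigeraghty} and Emerton \cite{emerton} over number fields, one expects instead that it is Eisenstein, meaning that the associated Galois representations are reducible. We prove this for $\SL_n$, and for its anisotropic inner forms under a genericity hypothesis, away from finitely many primes $\ell$.

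We first fix notation. Let $F$ be a global function field of characteristic $p$ with adele ring $\A$, and write $q_v$ for the size of the residue field at a place $v$. Let $n \ge 2$, let $D$ be either $M_n(F)$ or a central division algebra of degree $n$ over $F$, and let $G = D^\times$. Let $S$ be a nonempty finite set of places at which $D$ splits. For $v \in S$, let $\cB_v$ be the building of $\PGL_n(F_v)$ and let $G_v^0 \subset \GL_n(F_v)$ be the subgroup of matrices with unit determinant. We write $\cB_S$ and $G_S^0$ for the products over $S$.

Fix a finite set $\Sigma \supset S$ outside of which $D$ splits. Throughout, a \emph{level} is a compact open subgroup of the form $K_\Sigma \times \prod_{w \notin \Sigma} \GL_n(\cO_w)$ that is \emph{neat}, in the sense that it lies in a principal congruence subgroup at some place of $\Sigma \setminus S$. For a level $K \subset G(\A^S)$ and a central idele $a$ of positive degree, put
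\[
\cX = G(F) \backslash \bigl( \cB_S \times G(\A) / a^{\Z} K G_S^0 \bigr).
\]
This polysimplicial complex has dimension $(n-1)|S|$. It is a finite disjoint union of quotients $\Gamma \backslash \cB_S$, where $\Gamma$ is an $S$-congruence subgroup of $\SL_1(D)$ whose finite subgroups are $p$-groups. Once $p$ is inverted, the cohomology of $\cX$ is therefore the sum of the cohomology of these groups.

Let $\ell \ne p$ be a prime, and let $\cO$ be the ring of integers of a finite extension of $\mathbb{Q}_\ell$, with uniformizer $\lambda$ and residue field $k$. The Hecke algebra $\T = \cO[T_{w,1}, \dots, T_{w,n}, T_{w,n}^{-1} : w \notin \Sigma]$ acts on the cohomology of $\cX$. With $T_{w,0} = 1$, the Hecke polynomial at $w$ is
\[
P_w(z) = \sum_{i=0}^n (-1)^i q_w^{i(i-1)/2}\, T_{w,i}\, z^{n-i}.
\]

\begin{definition}
Let $\m \subset \T$ be a maximal ideal with residue field $k$.
\begin{enumerate}
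\item The ideal $\m$ is \emph{non-Eisenstein} if there is a continuous, absolutely irreducible representation $\rhobar \colon \Gal(\overline{F}/F) \to \GL_n(k)$, unramified outside $\Sigma$, such that the geometric Frobenius at each $w \notin \Sigma$ has characteristic polynomial $P_w \bmod \m$.
\item A non-Eisenstein ideal is \emph{generic} if there is an element $g$ for which the eigenvalues $\alpha_1, \dots, \alpha_n$ of $\rhobar(g)$ satisfy $\alpha_i \ne \varepsilon(g) \alpha_j$ for all $i \ne j$. Here $\varepsilon$ is the mod $\ell$ cyclotomic character.
\item A place $v$ is \emph{good} if $\ell$ does not divide $\prod_{i=1}^{n-1} (q_v^i - 1)$.
\end{enumerate}
\end{definition}

For example, $\m$ is generic as soon as the geometric monodromy group of $\rhobar$ contains an element with $n$ distinct eigenvalues.

\begin{theorem}\label{thm:main}
Let $\m$ be non-Eisenstein, and assume one of the following.
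\begin{enumerate}
\item $D = M_n(F)$, and all places of $S$ are good with at most one exception.
\item $D$ is a division algebra, all places of $S$ are good, and $\m$ is generic.
\end{enumerate}
Then for every level $K$,
\[
H^i(\cX, k)_\m = 0 \quad \text{and} \quad H^i(\cX, \cO)_\m = 0 \qquad \text{for } i \ne (n-1)|S|,
\]
and $H^{(n-1)|S|}(\cX, \cO)_\m$ is a finite free $\cO$-module.
\end{theorem}

Two ranges of degrees are classical when $D$ is split. Degree $1$ is controlled by the congruence subgroup property, and for $n = 2$ and $|S| = 2$ the statement is a form of Ihara's lemma; see \cite{serre} and, for the role of $S$-arithmetic homology in level raising and lowering, \cite{calegarivenkatesh}. Degrees below $n-1$ are controlled by the Solomon--Tits theorem, as in the theory of modular symbols. Neither range grows with $S$. We know of no earlier result over function fields that covers the degrees between these ranges and $(n-1)|S|$.

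The idea of the proof is to treat the places of $S$ one at a time. Suppose the theorem is known for a single place $v$. The cochain complex in the direction of $v$ is then a \emph{left} resolution of its top cohomology $B$, the new quotient at $v$, by spaces of automorphic forms. We must show that the cohomology of the remaining places with coefficients in $B$ vanishes in low degrees, and for this a left resolution is useless. The chain complex at $v$ does give a \emph{right} resolution, but of a different module, namely the module $B'$ of harmonic cochains. The natural map $B' \to B$ is an isomorphism after inverting $\ell$, and its cokernel measures congruences between old and new forms, so it cannot be used integrally.

We construct a different isomorphism between $B$ and $B'$. Both modules occur in the middle cohomology of the modular variety with pole at $v$, as the parts on which Frobenius at $v$ acts by $1$ and by $q_v^{n-1}$. Since $\rhobar$ is irreducible, the two projectors are conjugate in the image of the group ring of the \emph{global} Galois group. A conjugating element commutes with change of level at all other places, which is what the induction requires. Playing the irreducibility of $\rhobar$ against the filtration at a place of bad reduction goes back to Mazur's principle and to Ribet \cite{ribet}, and the algebra involved is that of Carayol \cite{carayol}.

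When $D$ is a division algebra there is no Tits building, and even the case of one place needs geometry. The complexes $\cX$ with $|S| = 1$ include the Ramanujan complexes of \cite{lsv}. For them we prove a more precise statement, which makes no assumption on $\m$.

\begin{theorem}\label{thm:segments}
Let $D$ be a division algebra and let $S = \{v\}$ with $v$ good. Let $\m \subset \T$ be a maximal ideal with $H^i(\cX, k)_\m \ne 0$. Then for all but finitely many $w$ there is $\alpha_w \in \overline{k}^\times$ such that $P_w \bmod \m$ is divisible by
\[
(z - \alpha_w)(z - q_w \alpha_w) \cdots (z - q_w^{\,n-i-1} \alpha_w).
\]
\end{theorem}

The geometric part of this theorem is the function field analogue of Boyer's vanishing theorem for Kottwitz--Harris--Taylor varieties \cite{boyer2019}; see also \cite{caraianischolze}. As in Boyer's work, it rests on the affineness of Newton strata, which we obtain from Hasse invariants following Ito \cite{ito}.

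Our results fall short of the full expectation, which is stated as Conjecture~\ref{conj}. We exclude finitely many primes $\ell$ for each $S$, we assume genericity for division algebras, and we treat no other groups.

In Section~\ref{sec:complexes}, we express the cohomology of $\cX$ by complexes of automorphic functions and show that they become finite after localization.

In Section~\ref{sec:varieties}, we review the uniformization of Drinfeld--Stuhler modular varieties and find $B$ and $B'$ in their cohomology.

In Section~\ref{sec:one place}, we treat a single place and prove Theorem~\ref{thm:segments}.

Finally, in Section~\ref{sec:several places}, we compare $B$ with $B'$ and prove Theorem~\ref{thm:main}.

\tableofcontents

\section{Complexes of automorphic functions}\label{sec:complexes}

All our statements may be checked after a finite extension of $\cO$, and we make such extensions freely. The letter $\Lambda$ denotes $\cO$ or one of its quotients.

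\subsection{Cochains and chains}

For $j \in \Z$, let $G(\A)_j$ be the set of elements whose reduced norm has degree $j$. For a level $K' \subset G(\A)$, let $\cA_j(K', \Lambda)$ be the module of all $\Lambda$-valued functions on $G(F) \backslash G(\A)_j / K'$, and let $\cA_j^c(K', \Lambda)$ be the submodule of functions with finite support. If $D$ is a division algebra, this double quotient is finite.

For $v \in S$, label the vertices of a chamber of $\cB_v$ by $0, \dots, n-1$. For a nonempty subset $\tau$ of the labels, let $P_{v,\tau} \subset G_v^0$ be the parahoric subgroup fixing the corresponding face. Given a level $K^v \subset G(\A^v)$, put
\[
C_v^i \cA_j(K^v, \Lambda) = \bigoplus_{|\tau| = i+1} \cA_j(K^v P_{v,\tau}, \Lambda), \qquad 0 \le i \le n-1.
\]
These modules carry two differentials. The map $d \colon C_v^i \to C_v^{i+1}$ is the alternating sum of the inclusions, and the map $\partial \colon C_v^i \to C_v^{i-1}$ is the alternating sum of the trace maps. Both commute with $d$ at any other place. For a level $K \subset G(\A^S)$, we write $C_S \cA_j(K, \Lambda)$ for the total complex obtained by using $d$ at every place of $S$.

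The group $G_v^0$ acts on $\cB_v$ with a chamber as strict fundamental domain. Hence $C_S \cA_j(K, \Lambda)$ is the cellular cochain complex of
\[
\cX_j = G(F) \backslash \bigl( \cB_S \times G(\A)_j / K G_S^0 \bigr).
\]
The space $\cX$ is the disjoint union of the $\cX_j$ for $0 \le j < n \deg a$.

Now let $S = \{v\}$, and let $\Gamma \backslash \cB_v$ run over the components of $\cX_j$. Then $(C_v \cA_j, \partial)$ is the complex of $\Gamma$-invariant locally finite chains on $\cB_v$. The kernel of $\partial$ in degree $n-1$ is the module of invariant \emph{harmonic cochains}: the functions on chambers whose sum over the chambers containing any given panel is zero. Stabilizers of simplices are finite $p$-groups, so summation over $\Gamma$ identifies the coinvariants of finite chains with the invariant chains of finite support modulo $\Gamma$. Thus $(C_v \cA_j^c, \partial)$ computes $\bigoplus_\Gamma H_*(\Gamma, \Lambda)$, and its dual is $(C_v \cA_j, d)$.

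Under this duality the Hecke operator of a double coset is transposed to that of the inverse double coset. We write $\m \mapsto \m^\vee$ for the resulting involution on ideals. It replaces $\rhobar$ by a twist of its dual, so it preserves the properties of being non-Eisenstein and generic.

\subsection{Hecke operators of degree zero}

We grade $\T$ by $\deg T_{w,i} = i \deg w$. The subring $\T^0$ of degree zero preserves each $\cA_j$. For a maximal ideal $\m$ with residue field $k$, let $\m^0 = \m \cap \T^0$.

\begin{lemma}\label{lem:twist}
Let $\theta, \theta' \colon \T \to \overline{k}$ be $\cO$-algebra homomorphisms that agree on $\T^0$. Then there is $c \in \overline{k}^\times$ with $\theta'(x) = c^{\deg x} \theta(x)$ for all homogeneous $x$.
\end{lemma}

\begin{proof}
Let $T$ be a homogeneous unit of degree $N > 0$. If $x$ and $y$ have degree $e$, then $x y^{N-1} T^{-e}$ and $y^N T^{-e}$ lie in $\T^0$. The second element shows that $\theta(y) = 0$ if and only if $\theta'(y) = 0$. Together, the two show that $\theta'(x)/\theta(x)$ depends only on $\deg x$ whenever it is defined. The degrees for which it is defined form a submonoid of $\Z$ containing $\pm N$, hence a subgroup. The ratio is a character of this subgroup, and it extends to $\Z$.
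\end{proof}

In this situation we call $\ker \theta'$ a \emph{twist} of $\ker \theta$. Twisting multiplies the roots of $P_w$ by $c^{\deg w}$. It preserves the properties of being non-Eisenstein and generic, as well as the conclusion of Theorem~\ref{thm:segments}.

\subsection{Removing the cusps}

\begin{lemma}\label{lem:cusps}
Let $D = M_n(F)$, let $K' \subset G(\A)$ be a level, and let $\m$ be non-Eisenstein. There is an element $t \in \T^0 \setminus \m$ that annihilates every $\Lambda$-valued function on $L(F) N(\A) \backslash G(\A) / K'$, for every proper standard parabolic subgroup $P = LN$.
\end{lemma}

\begin{proof}
Hecke operators act by finite correspondences, so it suffices to treat $\cO$-valued functions of finite support. Fix an isomorphism $\qlbar \cong \mathbb{C}$. By the spectral decomposition for $L$ \cite[Chapter~VI]{mw}, an operator annihilates these functions if it vanishes on every Hecke eigensystem in the corresponding $L^2$-spectrum. Such an eigensystem is that of an unramified twist of a cuspidal datum $(\pi_1, \dots, \pi_r)$ with $r \ge 2$. At a fixed level, only finitely many cuspidal data occur up to twist.

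Normalize the $\pi_i$ to have central characters of finite order, and let $\rho_i$ be their Galois representations \cite{lafforgue}. After enlarging $\cO$, each datum gives a homomorphism of graded rings
\[
\xi \colon \T \to \cO[z_1^{\pm 1}, \dots, z_r^{\pm 1}], \qquad \deg z_i = 1,
\]
which sends $P_w$ to the characteristic polynomial of Frobenius at $w$ on $\bigoplus_i \rho_i \otimes z_i^{\deg}$. Every element of the graded ideal $I = \bigcap_\xi \ker \xi$ annihilates the functions in question.

The Frobenius eigenvalues of $\rho_i$ are $\ell$-adic units, and $P_w$ is monic with invertible constant term. Hence $z_i^{\pm \deg w}$ is integral over $\xi(\T)$, and $\xi$ is finite. If $\m$ contained $\ker \xi$, it would be the preimage of a maximal ideal. By the Chebotarev and Brauer--Nesbitt theorems, $\rhobar$ would then be reducible over $\overline{k}$. So $I \not\subset \m$, and there is a homogeneous element of $I$ outside $\m$. A suitable power of it, multiplied by a power of some $T_{w,n}$, has degree zero.
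\end{proof}

\begin{definition}
For a non-Eisenstein ideal $\m$, put $M_j(K') = \cA_j(K', \cO)_{\m^0}$.
\end{definition}

\begin{corollary}\label{cor:finite}
The $\cO$-module $M_j(K')$ is finite free, and
\[
M_j(K') \otimes_\cO \Lambda = \cA_j(K', \Lambda)_{\m^0} = \cA_j^c(K', \Lambda)_{\m^0}.
\]
\end{corollary}

\begin{proof}
The localization of a finite $\cO$-module at $\m^0$ is a direct summand, which settles the case of a division algebra. In the split case, the operator $t$ of Lemma~\ref{lem:cusps} sends $\cA_j(K', \cO)$ into the module of $\cO$-valued cusp forms on $G(F) \backslash G(\A)_j / K'$. By Harder's theorem these forms are supported in a fixed finite set \cite[I.2.9]{mw}. So the cusp forms, $\cA_j^c(K', \cO)$ and $\cA_j(K', \cO)$ all have the same localization. The assertion for $\Lambda$ follows by reduction.
\end{proof}

\section{Drinfeld--Stuhler modular varieties}\label{sec:varieties}

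In this section we fix a place $v \in S$, which we assume to be good, and a level $K^v \subset G(\A^v)$.

\subsection{Review of uniformization}

Let $Y = Y(K^v)$ be the modular variety over $F$ with pole $v$ and level $K^v$. If $D = M_n(F)$, it classifies Drinfeld modules of rank $n$ over the ring of functions regular away from $v$ \cite{drinfeld}. If $D$ is a division algebra, it classifies $\mathcal{D}$-elliptic sheaves modulo shift of the index, where $\mathcal{D}$ is a sheaf of maximal orders \cite{lrs}. It is smooth of dimension $n-1$, and it is projective in the second case. Hecke correspondences away from $v$ and change of level are defined over $F$. We write $H^i(Y, \Lambda)$ for the \'etale cohomology of $Y_{\overline{F}}$.

Let $\Omega$ be the complement of the $F_v$-rational hyperplanes in $\mathbb{P}^{n-1}_{F_v}$. There is an isomorphism of rigid analytic spaces over $F_v$,
\begin{equation}\label{eqn:uniformization}
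Y^{\mathrm{an}} \cong G(F) \backslash \bigl( \Omega \times G(\A^v) / K^v \bigr),
\end{equation}
compatible with Hecke correspondences and change of level \cite[\S 6]{drinfeld}, \cite[\S 4.4]{blumstuhler}; see also \cite{spiess}. Since the level is neat, each group $\Gamma$ occurring on the right acts freely on $\Omega$.

The geometric cohomology of $\Omega$ was computed by Schneider and Stuhler \cite{schneiderstuhler}. For finite $\Lambda$, it vanishes in degrees above $n-1$, and
\begin{equation}\label{eqn:omega}
H^s(\Omega, \Lambda) \cong \Hom(\Sp_s, \Lambda)(-s), \qquad 0 \le s \le n-1,
\end{equation}
where $\Sp_s$ is a generalized Steinberg representation of $\PGL_n(F_v)$. Here $\Sp_0$ is trivial and $\Sp_{n-1} = \St$ is the Steinberg representation, whose dual is the module of harmonic cochains on $\cB_v$.

\subsection{The extreme weights}

Fix a geometric Frobenius element $\varphi$ in a decomposition group at $v$. If $H$ is a finite $\cO$-module with an action of $\varphi$, let $H^{(s)}$ be the largest direct summand on which $\varphi - q_v^s$ is topologically nilpotent. Since $v$ is good, the elements $1, q_v, \dots, q_v^{n-1}$ are distinct in $k$.

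\begin{proposition}\label{prop:weights}
We have $H^i(Y, \Lambda) = \bigoplus_{s=0}^{n-1} H^i(Y, \Lambda)^{(s)}$. There are isomorphisms
\begin{align*}
H^i(Y, \Lambda)^{(0)} &\cong \bigoplus_{0 \le j < \deg v} H^i \bigl( C_v \cA_j(K^v, \Lambda), d \bigr), \\
H^{n-1}(Y, \Lambda)^{(n-1)} &\cong \bigoplus_{0 \le j < \deg v} \ker \bigl( \partial \mid C_v^{n-1} \cA_j(K^v, \Lambda) \bigr),
\end{align*}
compatible with $\T^0$ and with pullback to a smaller level.
\end{proposition}

\begin{proof}
Suppose first that $\Lambda$ is finite. The cohomology of $Y$ agrees with that of its analytification \cite{berkovich}. So \eqref{eqn:uniformization} gives a $\varphi$-equivariant spectral sequence, functorial in the level,
\[
E_2^{r,s} = \bigoplus_\Gamma H^r(\Gamma, H^s(\Omega, \Lambda)) \Longrightarrow H^{r+s}(Y, \Lambda).
\]
By \eqref{eqn:omega}, $\varphi$ acts on row $s$ by $q_v^s$. The differences of these scalars are units, so the spectral sequence degenerates and
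\begin{equation}\label{eqn:rows}
H^i(Y, \Lambda)^{(s)} \cong \bigoplus_\Gamma H^{i-s}(\Gamma, \Hom(\Sp_s, \Lambda)).
\end{equation}
The valuation of the determinant identifies $\GL_n(F_v)/G_v^0$ with $\Z$. Therefore the projection
\[
\bigsqcup_{0 \le j < \deg v} G(\A)_j / K^v G_v^0 \longrightarrow G(\A^v) / K^v
\]
is a $G(F)$-equivariant bijection. The two formulas are now the cases $s = 0$ and $i = s = n-1$ of \eqref{eqn:rows}. All the groups involved are finite, so the case $\Lambda = \cO$ follows by passing to the limit.
\end{proof}

\subsection{Galois representations in characteristic zero}

The only global input we need is the description of the rational cohomology of $Y$, due to Laumon \cite[Chapter~12]{laumon} for $D = M_n(F)$ and to Laumon, Rapoport and Stuhler \cite[\S 14]{lrs} for division algebras. Let $\pi$ be a cuspidal automorphic representation of $G(\A)$ with $\pi_v \cong \St$. Then the $\pi^v$-part of the alternating sum of the cohomology of $Y$ is, as a virtual Galois representation, a multiple of an $n$-dimensional representation $r_\pi$. The characteristic polynomials of Frobenius on $r_\pi$ are the Hecke polynomials of $\pi$ at almost all places, up to a duality and a Tate twist that depend only on conventions.

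\begin{proposition}\label{prop:galois}
Let $\m$ be non-Eisenstein. There is an absolutely irreducible $n$-dimensional representation $\overline{r}$ of $\Gal(\overline{F}/F)$ over $k$, independent of $K^v$, with the following property. Let $H$ be the quotient of $H^{n-1}(Y, \cO)_\m$ by its torsion. Then every Jordan--H\"older factor of $H \otimes k$ is isomorphic to $\overline{r}$. Moreover, the modules $H^{(0)}, \dots, H^{(n-1)}$ have the same rank.
\end{proposition}

\begin{proof}
By \eqref{eqn:rows} and Shapiro's lemma,
\begin{equation}\label{eqn:ext}
H^i(Y, \cO)^{(s)}_\m \otimes \qlbar \cong \bigoplus_\pi \Ext^{i-s}_{\PGL_n(F_v)}(\Sp_s, \pi_v) \otimes (\pi^v)^{K^v}.
\end{equation}
Here $\pi$ runs, with multiplicity, over the cuspidal representations that are trivial on $F_v^\times$ and whose eigensystems reduce to $\m$. For a division algebra this is the computation of \cite[\S 5]{schneiderstuhler}. The same computation applies in the split case. Indeed, $\Sp_s$ has a finite resolution by representations compactly induced from finitely generated representations of stabilizers of simplices \cite[\S 6]{schneiderstuhler}. So the right side of \eqref{eqn:rows} is computed by a finite complex of automorphic functions of bounded level, and by Lemma~\ref{lem:cusps} only cusp forms survive localization.

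A term of \eqref{eqn:ext} vanishes unless $\pi_v$ has the cuspidal support of the trivial representation. Since $\pi_v$ is unitary, it is then trivial or Steinberg \cite{casselman}. If $\pi_v$ were trivial, $\pi$ would be a character by strong approximation, and $\rhobar$ would be reducible. So $\pi_v \cong \St$. The group $\Ext^{i-s}(\Sp_s, \St)$ has dimension one for $i = n-1$ and vanishes otherwise \cite{dat, orlik}. This proves the assertion on ranks, and it shows that the rational cohomology localized at $\m$ lies in degree $n-1$.

By the results recalled above, the semisimplification of $H \otimes \qlbar$ is then a sum of representations $r_\pi$ with $\pi$ as in \eqref{eqn:ext}. They all reduce to the same twist $\overline{r}$ of $\rhobar$ or of its dual.
\end{proof}

\section{The case of one place}\label{sec:one place}

The goal of this section is to prove Theorem~\ref{thm:segments} and the following proposition.

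\begin{proposition}\label{prop:one place}
Let $v \in S$ and let $\m$ be non-Eisenstein. If $D$ is a division algebra, assume that $v$ is good and that $\m$ is generic. Then for every level $K^v$ and every $j$, the complexes $(C_v M_j(K^v) \otimes k, d)$ and $(C_v M_j(K^v) \otimes k, \partial)$ are exact outside degree $n-1$.
\end{proposition}

\subsection{The split case}

This is the usual argument with modular symbols.

\begin{proof}[Proof of Proposition~\ref{prop:one place} for $D = M_n(F)$]
Let $I_v$ be the standard Iwahori subgroup, and let $t$ be given by Lemma~\ref{lem:cusps} for $K' = K^v I_v$. Put $Z = G(\A) / K^v G_v^0$. The sum over all $j$ of the complexes $(C_v \cA_j^c(K^v, k), \partial)$ computes $H_*(G(F), k[Z])$.

We first show that $t$ annihilates $H_*(P(F), k[Z])$ for every proper standard parabolic $P = LN$. The group $N(F)$ is a locally finite $p$-group, so it has no higher homology with coefficients in a $k$-module. It is dense in $N(\A^v)$, and $N(F_v) \subset G_v^0$, so it has the same orbits on $Z$ as $N(\A)$. Hence
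\[
H_*(P(F), k[Z]) = H_*(L(F), k[N(\A) \backslash Z]).
\]
We compute the right side using the extended building of $L(F_v)$. The stabilizers in $L(F)$ of the cells of its product with $N(\A) \backslash Z$ are finite $p$-groups. So the terms of the resulting complex are direct sums of modules of finitely supported functions on sets
\[
L(F) N(\A^v) \backslash \bigl( L(F_v)/Q \times G(\A^v)/K^v \bigr),
\]
with $Q$ a parahoric subgroup of $L(F_v)$ containing $I_v \cap L(F_v)$. Now $L(F_v)/(I_v \cap L(F_v))$ is a subset of $N(F_v) \backslash G(F_v) / I_v$. By pullback and extension by zero, each such module embeds $\T$-equivariantly into the functions on $L(F) N(\A) \backslash G(\A) / K'$. It is therefore annihilated by $t$.

The Solomon--Tits theorem gives an exact sequence of $k[G(F)]$-modules
\[
0 \to \St_F \to E_{n-2} \to \dots \to E_0 \to k \to 0,
\]
in which each $E_i$ is a sum of modules $k[G(F)/P(F)]$ with $P$ proper. Tensor it with $k[Z]$ and take homology. For $i < n-1$, we find that $H_i(G(F), k[Z])$ has a filtration of length at most $n-1$ by subquotients of sums of groups $H_*(P(F), k[Z])$. So it is annihilated by $t^{n-1}$. With Corollary~\ref{cor:finite}, this proves the assertion for $\partial$.

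Applying this to $\m^\vee$ and dualizing, we see that $H^i(C_v \cA_j(K^v, k), d)$ is annihilated by an element of $\T^0 \setminus \m$ for $i < n-1$. This proves the assertion for $d$.
\end{proof}

\subsection{Review of Newton strata}

For the rest of this section $D$ is a division algebra. For almost all places $w$, the variety $Y$ has a smooth projective model $\cY$ over $\cO_w$ \cite{lrs}. Let $\varpi$ be a uniformizer at $w$ and put $q = q_w$. We use the following facts from \cite{boyer1999}.
\begin{enumerate}
\item The scheme $\cY$ carries a one-dimensional divisible $\cO_w$-module $\cG$ of height $n$, and the deformations of a point of $\cY$ are those of $\cG$.
\item Let $Y_h$ be the locus in the geometric special fiber where the connected part of $\cG$ has height at least $h$. Then $Y_1 \supset Y_2 \supset \dots \supset Y_n$, the first term is the whole fiber, and $Y_h$ is smooth of pure dimension $n-h$.
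\item The scheme $\widetilde{\cY} \to \cY$ of Drinfeld level structures $\iota \colon \F_q^n \to \cG[\varpi]$ is finite and flat. For a subspace $U \subset \F_q^n$, the isogeny with kernel $\sum_{u \in U} [\iota(u)]$ defines a morphism $f_U \colon \widetilde{\cY} \to \cY$. The Hecke operator $T_{w,i}$ extends to a finite correspondence on $\cY$ whose pullback to $\widetilde{\cY}$ is the sum of the graphs of the $f_U$ with $\dim U = i$.
\end{enumerate}
The opposite convention in (3) would replace $\m$ by $\m^\vee$, which does not affect Theorem~\ref{thm:segments}.

\begin{lemma}\label{lem:affine}
For almost all $w$ and all $0 \le i \le n-1$, the restriction map
\[
H^i(Y, k) = H^i(Y_1, k) \longrightarrow H^i(Y_{n-i}, k)
\]
is injective.
\end{lemma}

\begin{proof}
By \eqref{eqn:uniformization} and \cite{mustafin}, the canonical bundle of $Y$ is ample. So the canonical bundle of $Y_1$ is ample for almost all $w$.

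Let $\omega$ be the dual of the Lie algebra of $\cG$ on $Y_1$, and let $\mathcal{M}$ be the reduction modulo $\varpi$ of the local shtuka of $\cG$. This is a vector bundle of rank $n$, and its Frobenius map fits into an exact sequence
\[
0 \to \omega \to \Fr^* \mathcal{M} \to \mathcal{M} \to \omega \to 0.
\]
Hence $(\det \mathcal{M})^{q-1}$ is trivial. First order deformations of $\cG$ are deformations of the line $\omega \subset \Fr^* \mathcal{M}$. By (1), the tangent bundle of $Y_1$ is thus $\omega^{-1} \otimes (\Fr^* \mathcal{M} / \omega)$. So the canonical bundle is $\omega^n$ up to torsion, and $\omega$ is ample.

On $Y_h$, multiplication by $\varpi$ has the form $x \mapsto a_h x^{q^h} + \cdots$ in a formal coordinate $x$ on $\cG$. The Hasse invariant $a_h$ is a section of $\omega^{q^h - 1}$ with zero locus $Y_{h+1}$. So $Y_h \setminus Y_{h+1}$ is smooth and affine of dimension $n-h$, and its compactly supported cohomology vanishes in degrees below $n-h$. It follows that $H^i(Y_h, k) \to H^i(Y_{h+1}, k)$ is injective for $h < n-i$.
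\end{proof}

\subsection{Factoring the Hecke polynomial}

Finite correspondences act on \'etale cohomology, compatibly with composition \cite[Lecture~6]{mvw}. With coefficients in $k$, we may allow correspondences with coefficients in $\Z[1/p]$. Isogenies preserve the height of the connected part, so $T_{w,i}$ restricts to a finite correspondence on $Y_h$. The restriction map in Lemma~\ref{lem:affine} is equivariant for these operators.

\begin{lemma}\label{lem:factor}
There are commuting finite correspondences $\Phi, T'_0, \dots, T'_{n-h}$ on $Y_h$, with coefficients in $\Z[1/p]$, such that
\[
P_w(z) = \prod_{s=0}^{h-1} (z - q^s \Phi) \cdot \sum_{b=0}^{n-h} (-1)^b q^{b(b-1)/2 + bh}\, T'_b\, z^{n-h-b}.
\]
\end{lemma}

\begin{proof}
A finite correspondence on $Y_h$ is determined by its fibers over the geometric generic points. At such a point the connected part of $\cG$ has height exactly $h$, and the connected--\'etale sequence splits. Choose a Drinfeld level structure $\iota$ there. Its kernel $U_0$ has dimension $h$. The subgroup attached to a subspace $U$ is $\ker(\Fr^a) \times \iota(U)$, where $a = \dim (U \cap U_0)$.

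Let $\Phi$ be the correspondence given by the quotient by $\ker \Fr$. Let $T'_b$ be the correspondence whose fiber is the sum of the quotients by all $b$-dimensional subspaces of the \'etale part of $\cG[\varpi]$. These are combinations of components of $T_{w,1}$ and $T_{w,b}$ respectively, so they are finite. Their denominators are inseparable degrees, hence powers of $p$. The description of their fibers shows that they commute.

The number of subspaces $U$ with $\dim (U \cap U_0) = a$ and with a given $b$-dimensional image in $\F_q^n / U_0$ is $\binom{h}{a}_q q^{b(h-a)}$. Therefore
\[
T_{w,i} = \sum_{a+b=i} \binom{h}{a}_{\!q}\, q^{b(h-a)}\, \Phi^a T'_b.
\]
For $i = a+b$, we have
\[
\frac{i(i-1)}{2} + b(h-a) = \frac{a(a-1)}{2} + \frac{b(b-1)}{2} + bh.
\]
The lemma now follows from the $q$-binomial theorem,
\[
\prod_{s=0}^{h-1} (z - q^s \Phi) = \sum_{a=0}^h (-1)^a q^{a(a-1)/2} \binom{h}{a}_{\!q} \Phi^a z^{h-a}. \qedhere
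\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:segments}]
We prove the conclusion under the weaker assumption that $H^i(\cX_j, k)_{\m^0} \ne 0$ for some $j$. Translating by an element of $\GL_n(F_v)$, we may assume that $0 \le j < \deg v$. By Proposition~\ref{prop:weights} and Lemma~\ref{lem:twist}, a twist $\m'$ of $\m$ occurs in $H^i(Y, k)$. By Lemma~\ref{lem:affine}, for almost all $w$ its system of eigenvalues for $T_{w,1}, \dots, T_{w,n}$ occurs in $H^i(Y_{n-i}, \overline{k})$. The corresponding eigenspace is preserved by the commuting operators of Lemma~\ref{lem:factor}, so it contains a common eigenvector. Take $\alpha_w$ to be the eigenvalue of $\Phi$, which is nonzero because $T_{w,n}$ is invertible. This gives the required factor of $P_w \bmod \m'$, and after twisting, of $P_w \bmod \m$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:one place} for division algebras]
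By the Chebotarev theorem, there are infinitely many $w$ for which no two roots of $P_w \bmod \m$ have ratio $q_w$. The previous proof then shows that $H^i(\cX_j, k)_{\m^0} = 0$ for $i < n-1$, where $\cX_j$ is formed with the single place $v$. This is the assertion for $d$. The assertion for $\partial$ follows by applying it to $\m^\vee$ and dualizing.
\end{proof}

\section{Passing to several places}\label{sec:several places}

\subsection{Comparing the extreme weights}

Let $v \in S$ be good, and let $\m$ be as in Proposition~\ref{prop:one place}. We abbreviate
\[
N^i(K^v) = \bigoplus_{0 \le j < \deg v} C_v^i M_j(K^v),
\]
and we define
\[
B(K^v) = \coker \bigl( d \colon N^{n-2} \to N^{n-1} \bigr), \qquad B'(K^v) = \ker \bigl( \partial \colon N^{n-1} \to N^{n-2} \bigr).
\]
The $N^i$ are finite free $\cO$-modules. By Proposition~\ref{prop:one place} and Nakayama's lemma, $B$ and $B'$ are free, and the sequences
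\begin{gather}
0 \to N^0 \xrightarrow{\ d\ } N^1 \xrightarrow{\ d\ } \cdots \xrightarrow{\ d\ } N^{n-1} \to B \to 0, \label{eqn:left} \\
0 \to B' \to N^{n-1} \xrightarrow{\ \partial\ } \cdots \xrightarrow{\ \partial\ } N^1 \xrightarrow{\ \partial\ } N^0 \to 0 \label{eqn:right}
\end{gather}
are exact and remain exact modulo $\lambda$. They are compatible with pullback to a smaller level.

\begin{theorem}\label{thm:comparison}
Let $\mathcal{K}$ be a finite set of levels in $G(\A^v)$. There are isomorphisms $B(K^v) \cong B'(K^v)$ for $K^v \in \mathcal{K}$ that commute with pullback along all inclusions between members of $\mathcal{K}$.
\end{theorem}

\begin{proof}
Let $H(K^v)$ be the quotient of $H^{n-1}(Y(K^v), \cO)_{\m^0}$ by its torsion. Since $B$ and $B'$ are free, Proposition~\ref{prop:weights} gives identifications
\[
H(K^v)^{(0)} = B(K^v), \qquad H(K^v)^{(n-1)} = B'(K^v),
\]
compatible with pullback. By Lemma~\ref{lem:twist}, $H(K^v)$ is the direct sum of its localizations at finitely many twists $\m'$ of $\m$. After enlarging $\cO$, these all have residue field $k$. We treat each $\m'$ separately, and put
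\[
H = \bigoplus_{K^v \in \mathcal{K}} H(K^v)_{\m'}.
\]
We may assume that $H \ne 0$.

Let $A$ be the image of $\cO[\Gal(\overline{F}/F)]$ in $\End_\cO(H)$. This is a finite $\cO$-algebra, so idempotents lift modulo its radical. Since $H$ is faithful, every simple $A$-module therefore occurs in $H \otimes k$. By Proposition~\ref{prop:galois} applied to $\m'$, there is only one simple $A$-module $\overline{r}$, and it is absolutely irreducible of dimension $n$. Thus
\[
A / \mathrm{rad}(A) \cong \End_k(\overline{r}).
\]

The projector $e_s$ onto $H^{(s)}$ is a polynomial in $\varphi$, so it lies in $A$. The rank of $e_s H$ is the rank of $e_s$ on $\overline{r}$ multiplied by the length of $H \otimes k$ as an $A$-module. By Proposition~\ref{prop:galois}, $e_0$ and $e_{n-1}$ therefore have the same rank on $\overline{r}$, so their images in $A / \mathrm{rad}(A)$ are conjugate. Idempotents that are conjugate modulo the radical are conjugate. Hence there is $u \in A^\times$ with $u e_0 u^{-1} = e_{n-1}$.

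The element $u$ preserves each summand $H(K^v)_{\m'}$, and it maps the image of $e_0$ isomorphically onto the image of $e_{n-1}$. It commutes with the pullback maps, because these are Galois equivariant.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

We keep $\Sigma$ and $\m$ fixed, and we prove the following statement by induction on $|S|$:
\begin{equation}\label{eqn:claim}
H^i \bigl( C_S M_j(K) \otimes k \bigr) = 0 \quad \text{for all levels } K \subset G(\A^S), \text{ all } j, \text{ and all } i < (n-1)|S|.
\end{equation}
For $|S| = 1$ this is Proposition~\ref{prop:one place}, which does not require the place to be good when $D$ is split.

Now suppose $|S| \ge 2$. Choose a good place $v \in S$, and put $S' = S \setminus \{v\}$ and $b = (n-1)|S'|$. The set $S'$ again satisfies the hypotheses of the theorem. Let $\mathcal{K}$ be the finite set of levels $K \prod_{v' \in S'} P_{v', \tau_{v'}}$. Given a module $E(K^v)$ for each $K^v \in \mathcal{K}$, together with compatible pullback maps, we can form the complex $C_{S'}(E \otimes k)$ as in Section~\ref{sec:complexes}. Its differential involves only pullback maps.

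The complex $C_{S'}(N^i \otimes k)$ is a direct sum of complexes $C_{S'} M_j(K P_{v,\tau}) \otimes k$. By the inductive hypothesis, it has no cohomology in degrees below $b$. By \eqref{eqn:right}, the complex $C_{S'}(B' \otimes k)$ is quasi-isomorphic to the total complex of
\[
C_{S'}(N^{n-1} \otimes k) \to C_{S'}(N^{n-2} \otimes k) \to \dots \to C_{S'}(N^0 \otimes k),
\]
with the terms placed in degrees $0, 1, \dots, n-1$. So it too has no cohomology in degrees below $b$. By Theorem~\ref{thm:comparison}, the same is true of $C_{S'}(B \otimes k)$. Finally, \eqref{eqn:left} gives a quasi-isomorphism
\[
\bigoplus_{0 \le j < \deg v} C_S M_j(K) \otimes k \longrightarrow C_{S'}(B \otimes k)[-(n-1)].
\]
This proves \eqref{eqn:claim} for $0 \le j < \deg v$. Translation by an element of $\GL_n(F_v)$ identifies $\cX_j$ with $\cX_{j + \deg v}$ compatibly with $\T^0$, so \eqref{eqn:claim} holds for all $j$.

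The complex $C_S M_j(K)$ consists of finite free $\cO$-modules and vanishes above degree $(n-1)|S|$. By \eqref{eqn:claim} and Nakayama's lemma, its cohomology is free and concentrated in that degree. By Corollary~\ref{cor:finite}, this complex computes $H^*(\cX_j, \cO)_{\m^0}$, and its reduction computes $H^*(\cX_j, k)_{\m^0}$. The space $\cX$ is a finite disjoint union of the $\cX_j$, and the localization of its cohomology at $\m$ is a direct summand of the localization at $\m^0$. The theorem follows. \qed

\subsection{The remaining primes}

When $D$ is split, the good places still give a range of vanishing for an arbitrary prime $\ell \ne p$.

\begin{corollary}
Let $D = M_n(F)$, let $\m$ be non-Eisenstein, and let $s$ be the number of good places in $S$. Then $H^i(\cX, k)_\m = 0$ for $i < (n-1) \min(|S|, s+1)$.
\end{corollary}

\begin{proof}
Choose $S_1 \subset S$ of size $\min(|S|, s+1)$ containing at most one place that is not good. Filter $C_S M_j(K) \otimes k$ by the degree in the directions outside $S_1$. The graded pieces are sums of complexes $C_{S_1} M_j(K_1) \otimes k$ for various levels $K_1$, shifted to the right, and \eqref{eqn:claim} applies to each of them.
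\end{proof}

At a place that is not good, Frobenius no longer separates the rows of the spectral sequence in Proposition~\ref{prop:weights}, and our argument does not apply. We expect the conclusion to hold nonetheless.

\begin{conjecture}\label{conj}
The conclusion of Theorem~\ref{thm:main} holds for every central simple algebra $D$ that splits at $S$, every prime $\ell \ne p$, and every non-Eisenstein ideal $\m$.
\end{conjecture}

\end{document}
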